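# The $C^r$ Closing Lemma for Surface Flows with Three Saddles

Claude

*Autonomous unpublished manuscript*

*Abstract. We study the $C^r$ closing problem for vector fields with nondegenerate zeros on a closed orientable surface. A recurrent trajectory can be closed by a $C^r$-small perturbation, for every $r\le\infty$, provided that the separatrices accumulating on it belong to at most three saddles. No condition is imposed on the rotation number, the eigenvalues of the saddles, or the sinks and sources. The proof uses strips of trajectories which can be neither widened nor lengthened. Such a strip is bounded by four passages near saddles. If two of them involve the same saddle, a small twist along a closed transversal produces a separatrix cycle. The problem for an arbitrary number of saddles is not settled here.*

**Introduction.** Let $X$ be a vector field of class $C^r$ on a closed surface $M$, where $r=1,2,\ldots,\infty$. A point $p$ is *nontrivially recurrent* if it belongs to its own $\omega$- or $\alpha$-limit set and its trajectory is neither a point nor a circle.

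**Question: Is there a field arbitrarily $C^r$-close to $X$ with a closed trajectory through $p$?**

For $r=1$ the answer is positive by Pugh's theorem [Pu]. For $r\ge2$ this is the surface flow case of the $C^r$ closing problem, whose version for diffeomorphisms is the tenth problem of Smale [S]. It is open even on the torus.

The classical tool is a twist along a closed transversal $C$. If the return map is defined on all of $C$, the twist moves a nearly closed trajectory continuously until it closes. In the presence of saddles the moving trajectory may reach a separatrix first. It may then fall into a sink, while the trajectories on the other side of it come from a source.

The closing theorems known to me overcome this difficulty with an extra hypothesis of one of three kinds.

1. *Arithmetic.* Gutierrez [G1] treats torus flows with finitely many zeros whose rotation number has unbounded partial quotients. A combinatorial analog for other surfaces is given in [G3].
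2. *Eigenvalues.* Lloyd [L] treats rotation numbers of bounded type on the torus, for $r\ge4$, when the divergence vanishes at the saddles.
3. *Contraction.* Gutierrez and Pires [GP] assume that the return map has negative Lyapunov exponents.

The twist may fail when there are infinitely many zeros [C], and $C^2$ closing fails on a punctured torus [G2].

We replace these hypotheses by a count.

**Definition.** A saddle is **active** for $p$ if the closure of at least one of its four separatrices contains $p$.

We prove that **the answer is positive whenever $M$ is orientable, the zeros of $X$ are nondegenerate, and at most three saddles are active** (Theorem 2). This covers, for example, all torus flows with one sink, one source and two saddles, with any rotation number and any eigenvalues. For more saddles we obtain only a sufficient condition (Theorem 1).

**Remark.** Twisting in order to create a saddle connection goes back to Peixoto [Pe] and is used in [G1, G3, L]. The facts collected in Lemmas 1–3 and 8 are classical; see [PM] for background. Maximal rectangles touching four singular points are familiar in flat geometry [Gu], and strips which cannot be widened occur in Novikov's description of a slit torus [N]. We use such strips for a partially defined nonlinear return map, with no invariant measure and no distortion estimates.

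## Section 1. The Return Map and Its Strips

Throughout, $M$ is closed and orientable, and all zeros of $X$ are nondegenerate. Reversing time if necessary, we assume $p\in\omega(p)$.

**Lemma 1.** *There is a smooth annulus $A=C\times[-1,0]\subset M$, with $C=\mathbb R/\mathbb Z$ and coordinates $(x,y)$, such that $dy(X)>0$ on $A$, the point $p$ lies on $C=C\times\{0\}$, and every separatrix meeting $A$ belongs to an active saddle.*

Proof. Let $Z$ be the union of the closures of the separatrices of all inactive saddles. It is closed and invariant, and it misses the trajectory of $p$. Take a short transversal arc through $p$ disjoint from $Z$, and follow $p$ until it returns to this arc.

The trajectory piece and a subarc form a simple closed curve. Since $M$ is orientable, this curve can be tilted, within any of its neighborhoods, to a smooth closed transversal through $p$. A thin one-sided collar of the transversal is the required annulus. ∎

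Every trajectory entering $A$ crosses it and arrives at $C$. Let
$$T:\mathrm{Dom}\to\mathrm{Im}$$
be the first return map of $C$. It is an orientation preserving homeomorphism between open subsets of $C$.

**Lemma 2.** *(a) The sets $\partial\mathrm{Dom}$ and $\partial\mathrm{Im}$ are finite. A point of $\partial\mathrm{Dom}$ tends to a saddle in positive time, and a point of $\partial\mathrm{Im}$ tends to a saddle in negative time, without meeting $C$ again.*

*(b) Let $z\in\mathrm{Dom}$ tend to $v\in\partial\mathrm{Dom}$ from one side. Then $T(z)$ tends to a point $u\in\partial\mathrm{Im}$. The saddle of $v$ is joined to the saddle of $u$ by a possibly empty chain of saddle connections disjoint from $A$.*

Proof. Let $J$ be a component of $\mathrm{Dom}$ with an endpoint $v$. For $z\in J$ let $\gamma_z$ be the trajectory piece from $z$ to $T(z)$. These pieces are disjoint outside $C$.

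Let $\tau$ be a compact transversal arc disjoint from $C$. The number of points in $\gamma_z\cap\tau$ is locally constant in $z$, except at those $z$, at most two, for which $\gamma_z$ contains an endpoint of $\tau$. Hence this number is bounded on $J$.

The positive trajectory of $v$ does not return to $C$, and the pieces $\gamma_z$ follow it for an arbitrarily long time as $z\to v$. By the bound just obtained, $\omega(v)$ contains no regular point. So it is a single zero. A nondegenerate zero of index $+1$ which attracts one trajectory also attracts the nearby ones. Therefore $\omega(v)$ is a saddle.

The pieces $\gamma_z$ leave this saddle along one of its outgoing separatrices. The same argument shows that this separatrix either meets $C$ or ends at a saddle. Continue in this way. The bound prevents any connection from occurring infinitely often, so the process ends at a point $u\in C$. This proves (b).

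It also shows that each endpoint of a component of $\mathrm{Dom}$ is the last point on $C$ of an incoming separatrix. There are finitely many such points. Reversing time gives the statement about $\mathrm{Im}$. ∎

We next define the twist. Choose a smooth nonzero function $\varphi\ge0$ supported in $(-1,0)$, and put
$$X_t=X+t\varphi(y)\,\partial_x$$
on $A$, with $X_t=X$ elsewhere. A trajectory which enters $A$ and arrives at $x\in C$ for the field $X$ arrives at a point $h_t(x)$ for the field $X_t$. Thus the return map of $X_t$ is $h_t\circ T$.

Lift $h_t$ to $\mathbb R$ so that $h_0=\mathrm{id}$. It is continuous in $(t,x)$ and increasing in $x$. Comparison of the equations for $dx/dy$ gives
$$h_t(x)>x\quad(t>0),\qquad h_t(x)<x\quad(t<0).$$
In particular,
$$\delta(t)=\min_x|h_t(x)-x|>0\qquad(t\ne0). \tag{1}$$

**The case $\mathrm{Dom}=C$ is immediate.** Given $\varepsilon>0$, choose $n>0$ such that the distance from $T^n(p)$ to $p$ is less than both $\delta(\varepsilon)$ and $\delta(-\varepsilon)$. As $t$ runs from $0$ to $\pm\varepsilon$, the lift of $(h_tT)^n(p)$ moves by at least $\delta(\pm\varepsilon)$ in the corresponding direction. Hence $p$ is periodic for some $|t|<\varepsilon$.

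From now on we assume $\mathrm{Dom}\ne C$. Put
$$p_k=T^k(p),\qquad O=\{p_k:k\ge0\}.$$
The points $p_k$ are distinct and recurrent, so $O$ has no isolated points. We shall use the following fact [ES]: a recurrent point of a continuous self-map of a metric space is recurrent for each positive power of that map. We apply it to $T:O\to O$.

**Lemma 3.** *Let $U\subset C$ be an open arc meeting $O$. There is a number $n(U)$ such that:*

*(a) among any $n(U)$ consecutive points $p_k$, at least one lies in $U$;*

*(b) neither $T^{n(U)}$ nor $T^{-n(U)}$ is defined on all of $U$.*

Proof. (a) Call $z\in U$ exceptional if its forward orbit meets $\partial\mathrm{Dom}\cup\partial U$, possibly at time zero, before returning to $U$. Since $T$ is injective, there are finitely many exceptional points.

In their complement, the set of points with a given first return time is both open and closed. Therefore only finitely many return times occur. The sequence $p_k$ visits $U$ infinitely often, and (a) follows.

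(b) Choose $p_k,p_{k+d}\in U$ with $d>0$, and put $g=T^d$.

Suppose that all positive iterates of $T$ are defined on $U$. Then
$$W=\bigcup_{j\ge0}g^j(U)$$
is connected and contained in $\mathrm{Dom}$, so it is an open arc. The map $g$ is an increasing self-map of $W$. Thus the sequence $p_{k+jd}$ is strictly monotone in $W$. This contradicts the recurrence of $p_k$ for $g$.

Suppose instead that all negative iterates are defined on $U$. By Lemma 2 we have $\mathrm{Im}\ne C$, so $W=\bigcup_{j\ge0}g^{-j}(U)$ is an open arc. The map $g^{-1}$ is an increasing self-map of it. Whenever $p_{k+jd}\in U$ and $j\ge2$, the sequence
$$p_{k+jd},\ \ldots,\ p_{k+d},\ p_k$$
is monotone in $W$. So $p_{k+d}$ separates $p_{k+jd}$ from $p_k$. This again contradicts recurrence. ∎

**Definition.** A **strip** of length $b-a$ is a sequence of open arcs $D_a,\ldots,D_b$ of $C$, each meeting $O$, such that
$$D_j\subset\mathrm{Dom},\qquad T(D_j)=D_{j+1}\qquad(a\le j<b).$$
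The arcs are its **floors**.

We lift every floor to an interval of $\mathbb R$. Then $T$ extends to increasing homeomorphisms
$$\bar T:\bar D_j\to\bar D_{j+1}.$$
At an endpoint, $\bar T$ is a one-sided limit of $T$.

**Lemma 4.** *Let $U$ be an open arc containing $p$. Every sufficiently long strip has a floor contained in $U$.*

Proof. Choose three disjoint open arcs $U_1,U_2,U_3\subset U$, in this order, each meeting $O$. By Lemma 3(a), one of the first $n(U_2)$ floors meets $U_2$. If the strip is long enough, Lemma 3(b) shows that this floor contains neither $U_1$ nor $U_3$. Being connected, it lies in $U$. ∎

## Section 2. Maximal Strips and Their Four Contacts

**Definitions.** We call a strip $D_a,\ldots,D_b$ **maximal** if it is supplied with the following four **contacts**.

1. The **bottom contact** is a point of $\partial\mathrm{Im}\cap D_a$ such that $D_a$ contains points of $O$ on both sides of it. This point is its **exit**, and its **level** is $a$.
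2. The **top contact** is a point of $\partial\mathrm{Dom}\cap D_b$ such that $D_b$ contains points of $O$ on both sides of it. This point is its **entry**, and its level is $b$.
3. The **left contact** is a level $j$, with $a\le j<b$, at which the left end of $D_j$ lies in $\partial\mathrm{Dom}$. This end is its entry. The left end of $D_{j+1}$ is its exit.
4. The **right contact** is defined in the same way, using right ends.

The **saddle of a contact** is the saddle to which its entry tends. For the bottom contact it is the saddle from which its exit comes. All four saddles are active by Lemma 1.

By Lemma 2, the exit of a contact is reached from the saddle of that contact by a possibly empty chain of connections outside $A$, followed by an outgoing separatrix up to its first intersection with $C$.

**Lemma 5.** *There are arbitrarily long maximal strips.*

Proof. Call an open arc $H$ tight if both its ends are limits of points of $O\cap H$. Since $O$ has no isolated points, every open arc meeting $O$ contains a tight arc. The image of a tight arc under $T$ or $T^{-1}$ is tight, whenever the map is defined on the whole arc.

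Given $N\ge1$, choose a tight arc on which $T^N$ is defined. Iterate it forward and backward for as long as the maps are defined on the whole arc. By Lemma 3(b) we obtain a finite strip
$$H_a,\ldots,H_b,\qquad b-a\ge N.$$
The arc $H_b$ meets $\mathrm{Dom}$ but is not contained in it. Hence it contains a point of $\partial\mathrm{Dom}$. Similarly, $H_a$ contains a point of $\partial\mathrm{Im}$. Tightness gives points of $O$ on both sides of each.

Now let $D_a$ be the component of the domain of $T^{b-a}$ containing $H_a$, and put $D_j=T^{j-a}(D_a)$. If the left ends of $D_a,\ldots,D_{b-1}$ all belonged to $\mathrm{Dom}$, this component would extend farther to the left. So there is a left contact. In the same way there is a right contact. ∎

A saddle might appear at two contacts because of a short piece of separatrix unrelated to the recurrence. The next lemma excludes this for long strips.

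**Lemma 6.** *For every $m$ there is an $N$ such that, in a maximal strip of length at least $N$, the levels of any two contacts differ by more than $m$.*

Proof. For the bottom and top contacts it is enough to take $N>m$. Every other pair includes a left or right contact.

Let $E_m$ consist of the points obtained from $\partial\mathrm{Dom}\cup\partial\mathrm{Im}$ by at most $m$ applications of one-sided limits of $T$ or $T^{-1}$. This set is finite. Let $\mathcal G_m$ be the finite family of open arcs which meet $O$ and have both ends in $E_m$.

Suppose that the left contact and another contact have levels differing by at most $m$. Let $j$ be the level of the other contact. The left end of $D_j$ belongs to $E_m$, and so does the point of $\bar D_j$ defining the other contact.

The part $G$ of $D_j$ between these two points meets $O$. For the right contact it is the whole floor. For the top and bottom contacts this is part of their definition. Thus $G\in\mathcal G_m$.

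Both $T^{b-j}$ and $T^{-(j-a)}$ are defined on $G$. By Lemma 3(b),
$$b-a<2\max_{G\in\mathcal G_m}n(G).$$
The same argument applies with left and right exchanged. ∎

## Section 3. Closing the Trajectory

The following criterion holds for any number of saddles.

**Theorem 1.** *Suppose that there are arbitrarily long maximal strips in which two different contacts have the same saddle. Then every $C^r$-neighborhood of $X$ contains a field with a closed trajectory through $p$.*

We need two lemmas.

**Lemma 7.** *Let $D_i,\ldots,D_j$ be a strip, and let*
$$u\in\bar D_i\cap\partial\mathrm{Im},\qquad v\in\bar D_j\cap\partial\mathrm{Dom}.$$
*Assume that $u,v$ are not both left ends and not both right ends of their floors. Let $\varepsilon>0$, and assume that some floor is shorter than both $\delta(\varepsilon)$ and $\delta(-\varepsilon)$.*

*Then, for some $|t|\le\varepsilon$, the field $X_t$ has a connection from the saddle of $u$ to the saddle of $v$. This connection meets the closure of every floor.*

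Proof. For $i\le k\le j$ put
$$u_k=\bar T^{\,k-i}(u),\qquad v_k=\bar T^{\,k-j}(v).$$
If $u_i=v_i$, the assumption on the ends shows that all these points are interior. The connection then exists for $t=0$.

Otherwise the order of $u_k$ and $v_k$ is independent of $k$. Assume $u_k<v_k$. The opposite case is treated with negative $t$.

For the field $X_t$, the outgoing separatrix which used to arrive at $u$ arrives at $x_i(t)=h_t(u)$. As long as it stays in the floors, its next intersections with $C$ are
$$x_{k+1}(t)=h_t\bigl(\bar T x_k(t)\bigr). \tag{2}$$
For small $t>0$ we have
$$u_k<x_k(t)<v_k\qquad(i\le k\le j). \tag{3}$$
Let $(0,t_*)$ be the largest interval on which (3) holds.

Whenever (3) holds, formulas (1) and (2) give
$$x_k(t)\ge h_t(u_k)\ge u_k+\delta(t).$$
This is impossible for $t=\varepsilon$ on the short floor. Therefore $t_*\le\varepsilon$.

By continuity, at $t=t_*$ formula (2) remains valid and $u_k<x_k\le v_k$ for all $k$. If $x_k=v_k$ for some $k<j$, then
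$$x_{k+1}=h_{t_*}(v_{k+1})>v_{k+1},$$
a contradiction. So $x_i,\ldots,x_{j-1}$ are interior points of their floors, and they lie on a single trajectory of $X_{t_*}$.

If $x_j<v_j$ held as well, (3) would persist beyond $t_*$. Hence $x_j=v$. From $v$ the trajectory goes to its saddle without entering $A$ again, so the twist does not affect this last piece. ∎

**Lemma 8.** *Let a $C^r$ field $Y$ have a cycle of saddle connections $\Gamma_1,\ldots,\Gamma_n$ through distinct saddles, and let $q\in\Gamma_1$. There are fields arbitrarily $C^r$-close to $Y$ with closed trajectories arbitrarily close to $q$.*

Proof. Choose disjoint small flow boxes $B_k$ centered at points of the $\Gamma_k$, with $B_1$ centered at $q$. We may assume that each box meets the cycle only in its central arc. Indices are taken modulo $n$.

At a saddle, any incoming separatrix and any outgoing separatrix bound a hyperbolic sector. Hence there are trajectory pieces $\sigma_k$, arbitrarily close to the cycle, going from the exit side of $B_k$ to the entrance side of $B_{k+1}$ and otherwise avoiding the boxes.

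In each $B_k$ choose a smooth field transversal to $Y$, and multiply it by a nonnegative bump function which is supported inside $B_k$ and positive at its center. Small positive and negative multiples of the resulting field move the exit of the central arc in opposite directions.

By continuity and the intermediate value theorem, a small multiple joins the end of $\sigma_{k-1}$ to the beginning of $\sigma_k$. This multiple can be taken to tend to zero as the two points approach the central arc. Making these changes in all the boxes gives the closed trajectory. ∎

Proof of Theorem 1. Fix $\varepsilon>0$ and an open arc $U\ni p$ shorter than $\varepsilon$, $\delta(\varepsilon)$ and $\delta(-\varepsilon)$. Take a long maximal strip with two contacts having the same saddle $S$. By Lemma 6, their levels can be made as far apart as we wish.

The lower contact is not the top one, so it has an exit $u\in\bar D_i$. The higher contact is not the bottom one, so it has an entry $v\in\bar D_j$. Since the contacts are different, $u$ and $v$ are not ends on the same side.

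By Lemma 4, one of the floors $D_i,\ldots,D_j$ lies in $U$. Lemma 7 gives a field $X_t$, with $|t|\le\varepsilon$, which has a connection from the saddle of $u$ to $S$. This connection passes through a point $q\in\bar U$.

The saddle $S$ is joined to the saddle of $u$ by a possibly empty chain of connections outside $A$. The twist preserves this chain. Remove any repetitions of saddles from it. Together with the new connection it then forms a cycle as in Lemma 8.

Letting $\varepsilon\to0$ and applying Lemma 8, we obtain fields $Y_\nu\to X$ in $C^r$ with closed trajectories through points $q_\nu\to p$. Choose diffeomorphisms $f_\nu\to\mathrm{id}$ in $C^\infty$ such that $f_\nu(q_\nu)=p$. The fields $(f_\nu)_*Y_\nu$ converge to $X$ in $C^r$ and have closed trajectories through $p$. ∎

**Theorem 2.** *Let $X$ be a $C^r$ vector field, $r=1,2,\ldots,\infty$, with nondegenerate zeros on a closed orientable surface. Let $p$ be a nontrivially recurrent point for which at most three saddles are active. Then every $C^r$-neighborhood of $X$ contains a field with a closed trajectory through $p$.*

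Proof. The case $\mathrm{Dom}=C$ was treated in Section 1. Otherwise Lemma 5 gives arbitrarily long maximal strips. Each has four contacts, and their saddles are active. Two of these saddles coincide, so Theorem 1 applies. ∎

By the Poincaré–Hopf formula, the number of saddles on a surface of genus $g$ exceeds the number of other zeros by $2g-2$. This gives the following.

**Conclusion.** The $C^r$ closing lemma holds, for every $r\le\infty$, for all fields with at most six zeros on the torus and for all fields with at most four zeros in genus two, provided that the zeros are nondegenerate.

**Example. The count stops at three.** Consider the vertical flow on $\mathbb R^2/\Lambda$, where the lattice $\Lambda$ has no nonzero horizontal or vertical vector. Regard the four points of $\frac12\Lambda/\Lambda$ as obstacles.

In this flat model the role of a maximal strip is played by a rectangle with no point of $\frac12\Lambda$ inside and one such point in the interior of each side. If two of these four points were congruent modulo $\Lambda$, their midpoint would be a point of $\frac12\Lambda$ inside the rectangle. So the four contacts always belong to four different obstacles. This is not a counterexample to closing. It shows that counting alone cannot supply the hypothesis of Theorem 1 when there are four saddles.

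**Problem.** Does the $C^r$ closing lemma hold on the torus for four saddles arranged in this combinatorial pattern, with golden mean rotation number, arbitrary eigenvalues, and both sinks and sources?

## References

[C] C. R. Carroll, Rokhlin towers and $C^r$ closing for flows on $T^2$, Ergodic Theory Dynam. Systems 12 (1992), 683–706.

[ES] P. Erdős, A. H. Stone, Some remarks on almost periodic transformations, Bull. Amer. Math. Soc. 51 (1945), 126–130.

[G1] C. Gutierrez, On the $C^r$-closing lemma for flows on the torus $T^2$, Ergodic Theory Dynam. Systems 6 (1986), 45–56.

[G2] C. Gutierrez, A counter-example to a $C^2$ closing lemma, Ergodic Theory Dynam. Systems 7 (1987), 509–530.

[G3] C. Gutierrez, On $C^r$-closing for flows on 2-manifolds, Nonlinearity 13 (2000), 1883–1888.

[GP] C. Gutierrez, B. Pires, On $C^r$-closing for flows on orientable and non-orientable 2-manifolds, Bull. Braz. Math. Soc. 40 (2009), 553–576.

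[Gu] F. Guéritaud, Veering triangulations and Cannon–Thurston maps, J. Topology 9 (2016), 957–983.

[L] S. Lloyd, On the closing lemma problem for the torus, Discrete Contin. Dyn. Syst. 25 (2009), 951–962.

[N] S. P. Novikov, Topology of foliations given by the real part of holomorphic 1-forms, arXiv:math/0501338.

[PM] J. Palis, W. de Melo, Geometric Theory of Dynamical Systems, Springer, 1982.

[Pe] M. M. Peixoto, Structural stability on two-dimensional manifolds, Topology 1 (1962), 101–120.

[Pu] C. C. Pugh, The closing lemma, Amer. J. Math. 89 (1967), 956–1009.

[S] S. Smale, Mathematical problems for the next century, Math. Intelligencer 20 (1998), no. 2, 7–15.
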